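\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\MM{{\mathbb M}}
\def\Z{\mathcal{Z}}
\def\Q{\mathcal{Q}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\def\wto{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\col}{col}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Relaxation under the constraint determinant positive]{Relaxation and Lipschitz approximation under the constraint determinant positive}
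\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Calculus of variations, hyperelasticity, quasiconvexity, relaxation, constraint determinant positive, truncation, Lavrentiev phenomenon.}


\begin{abstract}
We consider, in dimension $N\geq 3$, stored energies which are infinite for $\det F\leq 0$ and otherwise comparable to $|F|^p+\theta(\det F)$. Here $p>N$, and $\theta(t)$ blows up at $0$ like a power of $|\log t|$, or like $t^{-s}$ with $s<1/(N-1)$. We prove, with no polyconvexity assumption, that the relaxed density is the quasiconvex envelope in the sense of Morrey, and that it is an increasing limit of finite quasiconvex functions. For these energies Morrey's condition is therefore necessary and sufficient for weak lower semicontinuity, and it yields minimizers. We also prove that Lipschitz deformations are dense in energy in the pure displacement problem. The tool is a truncation theorem which makes the determinant of a map positive, with linear bounds on both terms of the energy.
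\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and preliminaries}

An elastic body cannot be turned inside out, nor crushed to zero volume at finite cost. For its stored energy $W:\MM^{N\times N}\to[0,+\infty]$ this means:
\begin{eqnarray}
&&W(F)<+\infty\hbox{ exactly when }\det F>0\,;\label{C1}\\
&&W(F)\to+\infty\hbox{ as }\det F\to0.\label{C2}
\end{eqnarray}
The classical theory of quasiconvexity requires instead
\begin{equation}\label{growth}
W(F)\leq C(1+|F|^p)\hbox{ for all }F\in\MM^{N\times N}.
\end{equation}
The purpose of this paper is to establish its two main theorems, on lower semicontinuity and on relaxation, for a standard class of energies satisfying \eqref{C1} and \eqref{C2}, without strengthening Morrey's definition.

Throughout, $N\geq3$, $p>N$ and $\Omega\subset\RR^N$ is a bounded Lipschitz domain. We fix a convex nonincreasing function $\theta:]0,+\infty[\to[1,+\infty[$, with $\theta(0^+)=+\infty$, such that
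\begin{equation}\label{theta}
\theta(tt')\leq C\theta(t)\theta(t')\ \hbox{ and }\ \theta(t)\leq C(1+t^{-s})\ \hbox{ for some }0<s<\frac1{N-1}.
\end{equation}
We put $G(F):=|F|^p+\theta(\det F)$ if $\det F>0$, and $G(F):=+\infty$ otherwise. Thus $G(FF')\leq CG(F)G(F')$. We assume that
\begin{equation}\label{hypW}
W:\MM^{N\times N}\to[0,+\infty]\hbox{ is continuous and }\ \frac1CG-C\leq W\leq CG.
\end{equation}
For example, take any continuous $W_0\geq0$ with $1+W_0(F)$ comparable to $1+|F|^p$, such as a multiwell energy, and add to it $|\log\det F|^r$ with $r\geq1$, or $(\det F)^{-s}$. The usual volumetric terms $-\log\det F$ and $(\log\det F)^2$ are covered, up to an additive constant.

The main results are in \S2. They follow from two truncation theorems (see \S3), which rest on a surgery of simplicial maps (see \S4) and on an inflation procedure (see \S5). We first recall the questions that they answer.

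\subsection{Quasiconvexity and lower semicontinuity}

For $\phi\in W^{1,p}(\Omega;\RR^N)$ let
$$
I(\phi):=\int_\Omega W(\nabla\phi(x))dx.
$$
The following notion goes back to Morrey \cite{morrey}. We write $Y:=]0,1[^N$.

\begin{definition}\label{defqc}
A Borel function $g:\MM^{N\times N}\to[0,+\infty]$ is quasiconvex if $g(F)\leq\int_Yg(F+\nabla\varphi)dx$ for all $F$ and all $\varphi\in W^{1,\infty}_0(Y;\RR^N)$. The largest quasiconvex function below $g$ is denoted by $\Q g$.
\end{definition}

In 1984, Ball and Murat \cite{ball-murat} showed that quasiconvexity is necessary for $I$ to be sequentially weakly lower semicontinuous (swlsc). In the same year, Acerbi and Fusco \cite{acerbi-fusco} obtained the converse below.

\begin{theorem}\label{AF}
If $g\geq0$ is continuous, quasiconvex and satisfies \eqref{growth}, then $\phi\mapsto\int_\Omega g(\nabla\phi)dx$ is swlsc in $W^{1,p}(\Omega;\RR^N)$.
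\end{theorem}

Under \eqref{C1} and \eqref{C2}, Ball's existence theory \cite{ball77} uses the stronger condition of polyconvexity. Replacing it by quasiconvexity is Problem 1 of his list \cite{ball02}. In the plane, Astala, Faraco, Guerra, Koski and Kristensen \cite{afgkk} have proved existence under a refinement of Morrey's condition.

\subsection{Relaxation}

Let $\overline I(\phi):=\inf\{\liminf_{k}I(\phi_k):\phi_k\wto\phi\hbox{ in }W^{1,p}\}$ and
$$
\hat\Z g(F):=\inf\left\{\int_Yg(F+\nabla\varphi)dx:\varphi\in W^{1,\infty}_0(Y;\RR^N)\right\}.
$$
By Vitali's covering theorem, the integral over $Y$ may be replaced by the mean over any cube or ball. We write $\Z g$ when $\varphi$ is restricted to be piecewise affine. In 1982, Dacorogna proved the following (see \cite{dacorogna}).

\begin{theorem}\label{Dac}
If $g\geq0$ is continuous and satisfies \eqref{growth}, then $\Q g=\hat\Z g=\Z g$, and this function is continuous. If $g$ is also $p$-coercive, it is the density of the relaxed functional.
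\end{theorem}

Anza Hafsa and Mandallena extended this theorem to the constraint $\det F\neq0$, and they pointed out the case of \eqref{C1} and \eqref{C2} as an open problem (see \cite[\S1.3 and \S2.3]{ahm}). Referring to \cite[\S2.2]{ball02}, they proposed to approach it by penalization. Let $W_n(F):=W(F)$ if $\det F>0$ and $W_n(F):=h_n(F)$ otherwise, where each $h_n$ satisfies \eqref{growth} and $h_n\uparrow+\infty$. Then $\Q W_n=\Z W_n$, and they asked the following (see \cite[\S2.4]{ahm}).

\begin{question}\label{question}
For a suitable choice of $h_n$, is $\overline I$ the integral functional with density $\sup_n\Q W_n$?
\end{question}

In 2015, Conti and Dolzmann \cite{conti-dolzmann} proved the upper bound $\overline I(\phi)\leq\int_\Omega\hat\Z W(\nabla\phi)dx$, and obtained equality when $\hat\Z W$ is polyconvex.

\subsection{Truncation and approximation}

The lower bound is classically proved by cutting off and truncating a sequence, and both operations destroy the sign of the determinant. Koumatos, Rindler and Wiedemann \cite{krw} restored this sign by convex integration when $p<N$; their method does not apply when $p\geq N$. Bene\v sov\'a and Kru\v z\'\i k \cite{benesova-kruzik} found a cut-off for planar bi-Lipschitz maps.

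A second difficulty is that Definition \ref{defqc} only involves Lipschitz maps, so a Lavrentiev gap has to be excluded. With mixed boundary conditions such gaps occur even for $p>N$ (see \cite{fhm,akm}). Sobolev homeomorphisms are strong limits of diffeomorphisms when $N=2$ \cite{iko} and, by the recent preprint \cite{openai}, when $N=3$. As noted in \cite{openai}, this does not give the convergence of an energy satisfying \eqref{C2}.

We do not try to produce homeomorphisms. Our maps are Lipschitz and injective almost everywhere, but they collapse some hypersurfaces. This has finite cost because $s<1/(N-1)$, and it reduces the topology of the problem to degree and connectedness.

\subsection{Degree}

Let $f\in W^{1,p}_{\rm loc}(\RR^N;\RR^N)$ be the identity outside a compact set $D$. Then $f$ has degree one, so $\sum_{f(x)=y}\operatorname{sgn}\det\nabla f(x)=1$ for a.e. $y$. Hence
\begin{equation}\label{degree}
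\int_{f^{-1}(B)}\det\nabla f\,dx=|B|\ \hbox{ for every bounded open set }B.
\end{equation}
If moreover $\det\nabla f>0$ a.e., then almost every point has a single preimage, and therefore $f(D)\subset D$.

\section{Relaxation under the constraint determinant positive}

\subsection{General theorem}

Our main result gives a positive answer to Question \ref{question} for the energies \eqref{hypW}. We take $h_n(F):=n(1+|F|^p)$ and put $W^n:=\min\{W,h_n\}$.

\begin{theorem}\label{main}
Under \eqref{theta} and \eqref{hypW} we have
$$
\overline I(\phi)=\int_\Omega\Q W(\nabla\phi(x))dx\ \hbox{ for all }\phi\in W^{1,p}(\Omega;\RR^N),
$$
with recovery sequences in $\phi+W^{1,p}_0(\Omega;\RR^N)$. Moreover,
\begin{equation}\label{formula}
\Q W=\hat\Z W=\sup_{n\geq1}\Q W^n=\sup_{n\geq1}\Q W_n=\sup_{n\geq1}\Z W_n.
\end{equation}
\end{theorem}

\begin{proof}
Put $\underline W:=\sup_n\Q W^n$. The essential point is the following lemma, proved in \S2.1.1.

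\begin{lemma}\label{key}
$\hat\Z W\leq\underline W$.
\end{lemma}

The function $\underline W$ is quasiconvex and $\underline W\leq W$. Every quasiconvex $g\leq W$ satisfies $g\leq\hat\Z W$. So Lemma \ref{key} gives $\underline W=\Q W=\hat\Z W$. Since $W^n\leq W_n\leq W$, we obtain \eqref{formula}.

If $\phi_k\wto\phi$, then $\liminf_kI(\phi_k)\geq\int_\Omega\Q W^n(\nabla\phi)dx$ for each $n$, by Theorems \ref{AF} and \ref{Dac}. By monotone convergence, $\overline I(\phi)\geq\int_\Omega\Q W(\nabla\phi)dx$.

Conversely, suppose that this integral is finite. By Jensen's inequality $G$ is quasiconvex, so $\Q W\geq\frac1CG-C$ and $G(\nabla\phi)\in L^1(\Omega)$. The next lemma then completes the proof. It is due to Conti and Dolzmann \cite{conti-dolzmann}, whose argument is recalled in \S2.1.2.

\begin{lemma}\label{CD}
If $G(\nabla\phi)\in L^1(\Omega)$, there exist $\phi_k\in\phi+W^{1,p}_0(\Omega;\RR^N)$ such that $\phi_k\wto\phi$ and $\limsup_kI(\phi_k)\leq\int_\Omega\hat\Z W(\nabla\phi)dx$.
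\end{lemma}
\end{proof}

\subsubsection{Proof of Lemma \ref{key}}
Let $\underline W(F)<+\infty$. By Theorem \ref{Dac} there are Lipschitz maps $u_n$, equal to $Fx$ outside $Y$, with $\int_YW^n(\nabla u_n)dx\leq\underline W(F)+\frac1n$. They are bounded in $W^{1,p}(Y;\RR^N)$, so a subsequence of their gradients generates a Young measure $\nu$. Since $W^n\uparrow W$,
$$
\int_Y\langle\nu_x,W\rangle dx\leq\underline W(F).
$$
In particular $\nu_x$ is carried by $\{\det>0\}$, and $\det F=\int_Y\langle\nu_x,\det\rangle dx>0$.

By the decomposition lemma \cite{fmp}, $\nu$ is also generated by the gradients of maps $\tilde u_k$, equal to $Fx$ outside $Y$, such that $|\nabla\tilde u_k|^p$ is equi-integrable. By density we can take them Lipschitz. Apply Theorem \ref{seq} to $F^{-1}\tilde u_k$, with $D=\overline Y$ and $D'$ a larger cube. The resulting maps $v_k$ are Lipschitz and equal to the identity outside $D'$. The sequence $F\nabla v_k$ generates $\nu$, and $W(F\nabla v_k)$ is equi-integrable. Therefore
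$$
|D'|\hat\Z W(F)\leq\lim_{k}\int_{D'}W(F\nabla v_k)dx\leq\underline W(F)+|D'\setminus Y|W(F).
$$
It remains to let $D'$ decrease to $\overline Y$.\hfill$\square$

\subsubsection{Proof of Lemma \ref{CD}}
Fix $\eps>0$ and let $B$ be the unit ball. Let $x_0$ be a Lebesgue point of $\nabla\phi$, $G(\nabla\phi)$ and $\hat\Z W(\nabla\phi)$, and put $F:=\nabla\phi(x_0)$. Choose a Lipschitz map $v$, equal to the identity outside $B$, with $\int_BW(F\nabla v)dz<|B|(\hat\Z W(F)+\eps)$. Then $G(\nabla v)\in L^1(B)$ and $v(\overline B)\subset\overline B$.

For small $r$ and $a\in B(x_0,r)$, put $\phi_{a,r}(x):=\phi(a+rv(\frac{x-a}r))$. For a.e. $a$ this map is in $W^{1,p}$ and obeys the chain rule, as one sees by approximating $\phi$ by smooth maps and integrating in $a$. The mean over $a$ of $r^{-N}\int_{B(a,r)}W(\nabla\phi_{a,r})dx$ is
$$
\int_B\left(\frac1{|B(x_0,r)|}\int_{B(x_0,r)}W\big(\nabla\phi(a+rv(z))\nabla v(z)\big)da\right)dz.
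$$
As $r\to0$, the inner mean tends to $W(F\nabla v(z))$ and stays below $C(x_0)G(\nabla v(z))$. Hence there are arbitrarily small balls $B(a,r)\ni x_0$ such that
$$
\int_{B(a,r)}W(\nabla\phi_{a,r})dx\leq\int_{B(a,r)}\big(\hat\Z W(\nabla\phi)+2\eps\big)dx.
$$
By Vitali's theorem, we can select finitely many disjoint such balls, of radius less than $\eps$, outside which the energy of $\phi$ is less than $\eps$. Replace $\phi$ by $\phi_{a,r}$ on each of them. As $\eps\to0$, the resulting maps are bounded in $W^{1,p}$, converge uniformly to $\phi$, and satisfy the required bound.\hfill$\square$

\subsection{Lower semicontinuity and existence of minimizers}

The next statement solves Problem 1 of \cite{ball02} for the energies \eqref{hypW}, quasiconvexity being understood as in Definition \ref{defqc}.

\begin{corollary}\label{existence}
Under \eqref{theta} and \eqref{hypW}, the following are equivalent:
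\begin{itemize}
\item[$\diamond$] $W$ is quasiconvex;
\item[$\diamond$] $W$ is the increasing limit of quasiconvex functions satisfying \eqref{growth};
\item[$\diamond$] $I$ is swlsc in $W^{1,p}(\Omega;\RR^N)$.
\end{itemize}
In that case, let $\Gamma\subset\partial\Omega$ have positive area, let $I(\phi_0)<+\infty$, and let $L$ be a continuous linear form on $W^{1,p}(\Omega;\RR^N)$. Then $I-L$ attains its minimum on $\{\phi:\phi=\phi_0\hbox{ on }\Gamma\}$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, each of the three assertions is equivalent to $W=\Q W$. Existence follows by the direct method.
\end{proof}

\subsection{Absence of the Lavrentiev phenomenon}

The following theorem concerns Problem 4 of \cite{ball02}. It requires no convexity of $W$.

\begin{theorem}\label{density}
Assume \eqref{theta} and \eqref{hypW}. Let $\phi_0$ be an orientation preserving $C^1$-diffeomorphism of $\RR^N$, and let $\phi\in\phi_0+W^{1,p}_0(\Omega;\RR^N)$ satisfy $I(\phi)<+\infty$. Then there exist Lipschitz maps $\phi_k$, equal to $\phi_0$ on $\partial\Omega$, such that $\phi_k\to\phi$ in $W^{1,p}(\Omega;\RR^N)$ and $I(\phi_k)\to I(\phi)$.
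\end{theorem}

\begin{proof}
Extend $u:=\phi_0^{-1}\circ\phi$ by the identity. Let $T_\eps$ be the flow of a smooth compactly supported vector field which points transversally into $\Omega$ along $\partial\Omega$. The map $u_\eps:=T_\eps\circ u\circ T_\eps^{-1}$ is the identity outside a compact subset of $\Omega$. As $\eps\to0$, $u_\eps\to u$ in $W^{1,p}$ and $G(\nabla u_\eps)$ is equi-integrable.

For fixed $\eps$, apply Theorem \ref{seq} to the mollifications of $u_\eps$, with $D'=\Omega$. We obtain Lipschitz maps $v_k$, equal to the identity outside $\Omega$, such that $\nabla v_k\to\nabla u_\eps$ in measure and $G(\nabla v_k)$ is equi-integrable. By Vitali's convergence theorem, $\phi_0\circ v_k\to\phi_0\circ u_\eps$ and $\phi_0\circ u_\eps\to\phi$, both in norm and in energy. A diagonal sequence has the required properties.
\end{proof}

\begin{remark}
We do not prove that $\Q W=\Z W$, and we do not treat $N=2$, $p\leq N$ or $s\geq1/(N-1)$. The last restriction is inherent in the method: Kangasniemi and Onninen \cite{ko} showed that $1/(N-1)$ is the exponent at which integrability of the distortion begins to restrict the homology of the fibres of a monotone map.
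\end{remark}

\section{Two truncation theorems}

\subsection{Truncation of a sequence}

\begin{theorem}\label{seq}
Let $D$ be a compact subset of a bounded open set $D'$, and let $f_k:\RR^N\to\RR^N$ be Lipschitz maps equal to the identity outside $D$. Suppose that $|\nabla f_k|^p$ is equi-integrable and that $\nabla f_k$ generates a Young measure $\nu$ with $\int_{D'}\langle\nu_x,G\rangle dx<+\infty$. Then there exist Lipschitz maps $v_k$, equal to the identity outside $D'$, such that:
\begin{itemize}
\item[$\diamond$] $|\{v_k\neq f_k\}|\to0$;
\item[$\diamond$] $\det\nabla v_k>0$ a.e., and $G(\nabla v_k)$ is equi-integrable on $D'$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $q\in]N,p[$. We apply Theorem \ref{trunc} below to $f_k$, with a parameter $K$, and use its notation $J_k$, $H_k$, $\eps_{k,K}$, $U_{k,K}$, $V_{k,K}$. Since the maximal operator is bounded on $L^{p/q}$ and on $L^\infty$, the sequence $H_k^p$ is equi-integrable on $D'$. Put
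$$
\beta(\delta):=\int_{D'}\int_{\{\det F\leq\delta\}}\theta(\det F)d\nu_x(F)dx,
$$
so that $\beta(\delta)\to0$ as $\delta\to0$. For all $K\geq1$ and $\delta>0$,
\begin{equation}\label{tail}
\limsup_k|D'\cap\{J_k\leq\delta\}|\leq\limsup_k\int_{D'\cap\{J_k\leq\delta\}}\theta\big(\max\{J_k,\tfrac1K\}\big)dx\leq\beta(\delta).
\end{equation}
In particular $\int J_k^-dx\to0$.

Let $D_1\subset D'$ be a compact neighbourhood of $D$. Outside $D_1$ we have $J_k=1$, and $H_k$ is bounded uniformly in $k$. So, for large $K$, the function $(H_k^N-KJ_k)^+$ vanishes there, and
$$
\eps_{k,K}\leq\int_{D_1\cap\{J_k\leq\delta\}}H_k^Ndx+\int_{D_1\cap\{H_k^N>K\delta\}}H_k^Ndx+K\int J_k^-dx.
$$
It follows that $\lim_K\limsup_k\eps_{k,K}=0$.

The $f_k$ converge uniformly to a map $f$ with $\det\nabla f=\langle\nu_x,\det\rangle>0$ a.e., and $f(D_1)\subset D_1$ by \S1.4. By Theorem \ref{trunc}(a), both $U_{k,K}$ and $V_{k,K}\subset D\cup U_{k,K}$ lie in $D'$ when $K$, and then $k$, are large. Moreover, by \eqref{degree},
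$$
|V_{k,K}|\leq|D'\cap\{J_k\leq\delta\}|+\frac1\delta\Big(|U_{k,K}|+\int J_k^-dx\Big).
$$
Hence $\lim_K\limsup_k|V_{k,K}|=0$.

Choose $K=K_k\to+\infty$ so slowly that $V_k:=V_{k,K_k}\subset D'$ for large $k$, that $|V_k|\to0$, and that \eqref{tail} still holds for $\delta=1,\frac12,\frac13,\dots$. Then $\Theta_k:=H_k^p+\theta(\max\{J_k,1/K_k\})$ is equi-integrable on $D'$. By Theorem \ref{trunc}(b)--(d), the corresponding maps $v_k$ satisfy
$$
\int_EG(\nabla v_k)dx\leq C\int_{E\cup V_k}\Theta_kdx\ \hbox{ for every measurable }E\subset D'.
$$
For the finitely many remaining indices we let $v_k$ be the identity.
\end{proof}

\subsection{Truncation of a map}

Let $q>N$, and let $f:\RR^N\to\RR^N$ be Lipschitz and equal to the identity outside a bounded set. Denoting by $M$ the uncentred maximal operator, we put, for $K\geq1$,
$$
J:=\det\nabla f,\qquad H:=\big(M[(1+|\nabla f|)^q]\big)^{1/q},\qquad g:=(H^N-KJ)^+.
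$$
From now on, $c$ and $C$ are positive constants depending only on $N$, $q$ and $\theta$. It is essential that they depend neither on $K$ nor on $f$.

\begin{theorem}\label{trunc}
Suppose that $g$ vanishes outside a compact set $D_1$, and put $\eps:=\int g\,dx$. There exist an open set $U$ and a Lipschitz map $v:\RR^N\to\RR^N$ such that, with $V:=f^{-1}(U)$:
\begin{itemize}
\item[(a)] $|U|\leq C\eps$, and $\dist(y,f(D_1))\leq C\eps^{1/N}$ for all $y\in U$;
\item[(b)] $v=f$ outside $V$, and $J\geq1/(K+1)$ a.e. outside $V$;
\item[(c)] $\det\nabla v>0$ and $|\nabla v|\leq CH$ a.e.;
\item[(d)] $\displaystyle\int_V\theta(\det\nabla v)dx\leq C\int_V\theta\big(\max\{J,\tfrac1K\}\big)dx$.
\end{itemize}
\end{theorem}

As in the Lipschitz truncation of \cite{acerbi-fusco}, the map is rebuilt over a level set of a maximal function. Here that level set lies in the target.

\begin{proof}
The proof has five steps.

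\subsubsection*{Step 1} {\em The set $U$.}
Define the measure $\mu(B):=\int_{f^{-1}(B)}g\,dx$. For a constant $\gamma\in]0,1]$, to be fixed in Step 3, let
$$
U:=\big\{y:\mu(B(y,r))>\gamma|B(y,r)|\hbox{ for some }r>0\big\}.
$$
This set is open, and (a) follows from its definition and the maximal inequality.

Outside $U$ the measure $\mu$ is at most Lebesgue measure. So for every compact $E\subset\{H^N>(K+1)J\}\setminus V$ we have
$$
\int_Eg\,dx\leq\mu(f(E))\leq|f(E)|\leq\int_E|J|dx.
$$
Since $g>|J|$ on $E$, this forces $|E|=0$, which proves the inequality in (b).

We may suppose that $U\neq\emptyset$. Put $t(y):=\dist(y,\RR^N\setminus U)$. Using a nearest point outside $U$, we get
\begin{equation}\label{musmall}
\mu(B(y,t(y)))\leq2^N\gamma|B(y,t(y))|\ \hbox{ for all }y\in U.
\end{equation}

\subsubsection*{Step 2} {\em Two triangulations.}
We use Whitney's construction. Let $h$ be a positive $1$-Lipschitz function on an open set, at most equal to the distance to the boundary. Then the set has a locally finite triangulation whose simplices belong, up to similarity, to a finite list depending only on $N$, and satisfy $ch(x)\leq\diam\tau\leq h(x)/10$ for each $N$-simplex $\tau$ and each $x\in\tau$. We say that it has mesh $h$.

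Let $\cL$ be a triangulation of $U$ of mesh $t$. We identify a simplex $\rho\in\cL$ with its set of vertices, and denote its barycentre by $\hat\rho$. For a vertex $a$, let $\St(a)$ be its closed star, and put $t_a:=t(a)$ and $B_a:=B(a,t_a/2)$. The balls $B_a$ have bounded overlap, and $B_a$ contains the stars of $a$ and of its neighbours. The barycentric coordinate $\lambda_a$, extended by zero, is $C/t_a$-Lipschitz.

Given $\eta>0$ and $x\in V$, let $h(x)$ be the largest $r$ such that
\begin{equation}\label{defh}
r^{1-N/q}\big\|1+|\nabla f|\big\|_{L^q(B(x,r))}\leq\eta\inf_{B(x,r)}t\circ f.
\end{equation}
This condition passes to sub-balls, so $h$ is $1$-Lipschitz. Also $B(x,h(x))\subset V$, and equality holds in \eqref{defh} for $r=h(x)$. By Morrey's inequality, the oscillation of $f$ on $B(x,h(x))$ is at most $C\eta\,t(f(x))$.

Let $\cK$ be a triangulation of $V$ of mesh $h$. The letter $\tau$ always denotes an $N$-simplex of $\cK$. We write $h_\tau:=\diam\tau$ and $t_\tau:=\max_\tau t\circ f$, and we let $\tau^+$ be the union of the simplices meeting $\tau$. Put $\kappa:=\frac1{4(N+1)}$ and fix $\eta$ so small that
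\begin{equation}\label{osc}
\hbox{each }\lambda_a\hbox{ oscillates by less than }\kappa\hbox{ on the convex hull of }f(\tau^+).
\end{equation}
The equality in \eqref{defh} gives
\begin{equation}\label{scales}
\int_\tau|\nabla f|^Ndx\leq Ct_\tau^N\qquad\hbox{and}\qquad\frac{t_\tau}{h_\tau}\leq CH\hbox{ on }\tau.
\end{equation}
The constants of this step do not depend on $\gamma$.

\subsubsection*{Step 3} {\em For each vertex $a$, a single component $O_a$ of $\{\lambda_a\circ f>\kappa\}$ contains $\{\lambda_a\circ f\geq2\kappa\}$.}
The open set $E:=\{\lambda_a>\kappa\}$ is connected. Each component $O$ of $f^{-1}(E)$ is mapped properly into $E$, with a degree $d_O$. We have $\int_OJ\,dx=d_O|E|$ and $\sum_Od_O=1$.

If $O$ misses $\{\lambda_a\circ f\geq2\kappa\}$, then $a\notin f(O)$ and $d_O=0$. Otherwise $O$ contains some $\tau$, by \eqref{osc}. Then \eqref{scales} and \eqref{musmall} give
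$$
Kd_O|E|\geq\int_OH^Ndx-\mu(E)\geq(c-C\gamma)t_a^N.
$$
Fix $\gamma$ so that the right-hand side is positive. All components of the second kind then have $d_O\geq1$, so there is exactly one.

\subsubsection*{Step 4} {\em Construction of $v$.}
A {\em refinement} of $\cK$ is a piecewise linear (PL) triangulation of $V$ in which every simplex of $\cK$ is a subcomplex. Its simplices are PL images of standard simplices, and they carry the corresponding barycentric coordinates. A refinement is {\em bounded} if on each $\tau$, read in the barycentric coordinates of $\tau$, it belongs to a finite list depending only on $N$ and $q$.

\begin{proposition}[surgery]\label{surgery}
There is a simplicial map $w$ from a bounded refinement of $\cK$ to $\cL$ such that:
\begin{itemize}
\item[(i)] if a vertex lying in $\tau$ is mapped to $b$, then $f(\tau)\subset B_b$;
\item[(ii)] every $N$-simplex of $\cL$ is the image of exactly one $N$-simplex;
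\item[(iii)] the fibre $w^{-1}(\hat\rho)$ is connected whenever $1\leq\dim\rho\leq N-1$.
\end{itemize}
\end{proposition}

(This is proved in \S4.) Let $\delta$ be an $N$-simplex of the refinement and $b$ a vertex of $w(\delta)$. Put
$$
\delta_b:=\big\{x\in\delta:\lambda_b(w(x))=\max_a\lambda_a(w(x))\big\}.
$$
These cells tile $V$.

\begin{proposition}[inflation]\label{inflation}
Let $m(\delta,b)>0$ be numbers with $\sum_\delta m(\delta,b)\leq1$ for each $b$. There is a locally Lipschitz map $v:V\to U$, injective outside a null set, such that for $\delta\subset\tau$ we have $v(\delta_b)\subset\St(b)$ and, a.e. on $\delta_b$,
$$
|\nabla v|\leq C\frac{t_b}{h_\tau}\qquad\hbox{and}\qquad|\det\nabla v|\geq\Big(\frac{t_b}{h_\tau}\Big)^Nm(\delta,b)\,\pi.
$$
Here $\pi$ is a positive function with $\int_{\delta_b}\pi^{-s}dx\leq C|\tau|$.
\end{proposition}

(This is proved in \S5.) Put $V_b:=f^{-1}(B_b)$. By (i), we can take $m(\delta,b):=c|\tau|/|V_b|$ for $\delta\subset\tau$. We extend the resulting map $v$ by $f$ outside $V$.

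\subsubsection*{Step 5} {\em Estimates.}
By (i) and \eqref{scales}, we have $|v-f|\leq Ct\circ f$ and $|\nabla v|\leq CH$ on $V$. Since $H$ is bounded, $v$ is Lipschitz on $\RR^N$. Almost every $y\in U$ has at most one preimage under $v$, the degree of $v$ is one, and $\det\nabla v\neq0$ a.e. in $V$. Hence $\det\nabla v>0$ a.e. in $V$, and (c) follows.

Put $j_b:=|B_b|/|V_b|$. On $\delta_b$ we have $\det\nabla v\geq cj_b\pi$, so $\theta(\det\nabla v)\leq C\theta(j_b)(1+\pi^{-s})$ by \eqref{theta}. Thus
\begin{equation}\label{sumb}
\int_V\theta(\det\nabla v)dx\leq C\sum_b|V_b|\theta(j_b).
\end{equation}
Since $H\geq1$ and $K\geq1$, we have $\max\{J,\frac1K\}\leq J+g$. By \eqref{degree} and \eqref{musmall},
$$
\int_{V_b}\max\{J,\tfrac1K\}dx\leq|B_b|+\mu(B_b)\leq Cj_b|V_b|.
$$
So $\max\{J,\frac1K\}\leq Cj_b$ on at least half of $V_b$, and there $\theta(j_b)\leq C\theta(\max\{J,\frac1K\})$. As the sets $V_b$ have bounded overlap, (d) follows from \eqref{sumb}.
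\end{proof}

\section{Surgery of simplicial maps}

This section proves Proposition \ref{surgery}. Cancelling preimages of opposite signs along arcs is a method of Hopf (see \cite{epstein}). That fibres can be made connected in dimension at least three is known from the theory of monotone maps (see Walsh \cite{walsh}). What we need in addition is that each $\tau$ takes part in a bounded number of operations. We obtain this from a cut inequality and a flow, a device used by Laczkovich \cite{laczkovich} for uniformly spread sets.

\subsection{Preliminaries}

We use two standard facts of PL topology. The first follows from the disc theorem by coning (see \cite{rs}); for the second see \cite{armstrong}.
\begin{itemize}
\item[(P1)] Let $B,B'$ be oriented PL $d$-balls, $d\geq2$, and let $P_1,\dots,P_j$ be disjoint PL $(d-1)$-balls in $\partial B$. Every orientation preserving PL embedding of $\bigcup P_i$ in $\partial B'$ extends to a PL homeomorphism $B\to B'$. For $d=2$ the embedding must also preserve the cyclic order.
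\item[(P2)] Every PL triangulation of the boundary of a compact PL manifold extends to the manifold.
\end{itemize}
Whenever a construction depends on data ranging in a finite set, we fix one outcome for each value of the data. This is how our refinements remain bounded.

We view a simplicial map $w$ into $\cL$ as a {\em colouring}: the vertex $x$ has colour $w(x)$. We fix a total order on the colours. A {\em facet} is a face of codimension one, and a {\em gallery} is a sequence of $N$-simplices in which consecutive terms share a facet.

Suppose that we star a simplex at an interior point, and give the new vertex the colour of a vertex $x$ of that simplex. This replaces $w$ by $w\circ r$, where $r$ is the simplicial map sending the new vertex to $x$. The map $r$ sends every old simplex onto itself, with connected point inverses. Hence:
\begin{itemize}
\item[(P3)] Such a subdivision does not change the number of components of $A\cap w^{-1}(y)$, for any finite old subcomplex $A$ and any $y$. It does not change the number or the signs of the $N$-simplices of $A$ mapped onto a given $N$-simplex.
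\end{itemize}

\subsection{Proof of Proposition \ref{surgery}}

For a closed simplex $\alpha\in\cK$ put
$$
\col(\alpha):=\{a:\alpha\cap O_a\neq\emptyset\}.
$$
This set increases with $\alpha$, and it is not empty because $\max_a\lambda_a\geq4\kappa$. By \eqref{osc},
\begin{equation}\label{carrier}
\lambda_a>0\hbox{ on the convex hull of }f(\tau),\hbox{ for every }a\in\col(\tau).
\end{equation}
So $\col(\tau)$ is a simplex of $\cL$. Consequently, any colouring of a refinement which uses only the colours $\col(\tau)$ in each $\tau$ defines a simplicial map.

Let $\cG_a$ be the graph whose nodes are the simplices $\tau$ meeting $O_a$ and whose edges are the facets meeting $O_a$. It is finite and has degree at most $N+1$. It is connected, since $O_a$ is open and connected.

\subsubsection*{Step 1} {\em A colouring with connected colour classes.}
Give each vertex $x$ of $\cK$ a colour in $\col(x)$. Star each facet $\alpha$ at $N+1$ interior points, and colour these with the elements of $\col(\alpha)$, using all of them.

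In each $\tau$, choose disjoint PL trees, one for each colour present on $\partial\tau$, each meeting $\partial\tau$ exactly in the vertices of its colour. This is possible by general position, since $N\geq3$. Extend the triangulation of $\partial\tau$ so that the trees are subcomplexes, and colour the trees accordingly. Colour the remaining vertices one at a time, each like an already coloured neighbour.

We obtain a bounded refinement $\cK_1$. For each $\tau\in\cG_a$, the vertices of colour $a$ in $\tau$ span a connected graph.

\subsubsection*{Step 2} {\em Sites and galleries.}
Let $\rho\in\cL$ with $\dim\rho\geq1$. An $N$-simplex has {\em type} $\rho$ if its set of colours is $\rho$ and no colour other than $\min\rho$ is repeated.

Let $\delta$ be an $N$-simplex of $\cK_1$. Starring it at an interior point of colour $b\in w(\delta)$ produces one simplex for each way of replacing a vertex by a vertex of colour $b$. One of them is coloured like $\delta$. By repeating this operation, we can therefore create in the interior of $\delta$ the following pairwise disjoint closed $N$-simplices, called {\em sites}:
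\begin{itemize}
\item[$\diamond$] two sites of type $\rho$ for each $\rho\subset w(\delta)$ with $1\leq\dim\rho\leq N-1$;
\item[$\diamond$] one site of type $w(\delta)$ if $\dim w(\delta)=N$.
\end{itemize}
Call the result $\cK_2$. By (P3), every simplex of $\cK_2$ with $N+1$ colours is a site. The vertices of colour $a$ in $\tau$ still span a connected graph, which we call $\Gamma_a(\tau)$.

Let $\cK_3$ be the second barycentric subdivision of $\cK_2$. Its vertices correspond to chains $\alpha_0\subset\dots\subset\alpha_k$ of simplices of $\cK_2$, and we give such a vertex the colour $\min w(\alpha_0)$. This is a sequence of subdivisions of the kind considered in (P3). It commutes with colour preserving isomorphisms between sites.

For $\tau\in\cG_a$, let $\cM_a(\tau)$ be the set of $N$-simplices of $\cK_3$ which lie in $\tau$, are not contained in a site, and meet $\Gamma_a(\tau)$. All their vertices have colour $a$. Their union is a regular neighbourhood of $\Gamma_a(\tau)$ in the manifold obtained from $\tau$ by deleting the interiors of the sites. So any two of them are joined by a gallery in $\cM_a(\tau)$.

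If $\tau$ and $\tau'$ are adjacent in $\cG_a$, their common facet has an interior vertex of colour $a$. Hence some member of $\cM_a(\tau)$ shares a facet with some member of $\cM_a(\tau')$. Thus every walk in $\cG_a$ can be followed by a gallery of colour $a$, with a bounded number of terms per step.

\subsubsection*{Step 3} {\em Pairing the sites of top type.}
Fix an $N$-simplex $\sigma\in\cL$ and put $a:=\min\sigma$. A site of type $\sigma$ is positive or negative according to the sign of $\det\nabla w$. For a set $A$ of nodes of $\cG_a$, let $d(A)$ be the signed number of such sites in $A$, and let $\#\partial A$ be the number of edges of $\cG_a$ leaving $A$. We claim that
\begin{equation}\label{cut}
d(\cG_a)=1\qquad\hbox{and}\qquad|d(A)|\leq C(1+\#\partial A).
\end{equation}

Choose a smooth probability density $\omega\leq Ct_a^{-N}$, supported in ${\rm int}(\sigma)\cap\{\lambda_a>3\kappa\}$, and write $[u]:=\omega(u)\det\nabla u$. Identifying $A$ with the union of its simplices, we have $d(A)=\int_A[w]dx$. For locally Lipschitz maps $u_0,u_1$ and $u_r:=(1-r)u_0+ru_1$, Piola's identity gives
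\begin{equation}\label{homotopy}
[u_1]-[u_0]=\operatorname{div}Z,\qquad Z:=\int_0^1\omega(u_r)(\operatorname{adj}\nabla u_r)(u_1-u_0)dr.
\end{equation}
Let $f_1$ be the affine interpolation of $f$ on $\cK$.

We first compare $w$ with $f_1$. By \eqref{carrier}, the points $f_1(x)$ and $w(x)$ lie in a common simplex of $\cL$. On a facet which misses $O_a$ we have $\lambda_a\circ w=0$ and $\lambda_a\circ f_1<3\kappa$, so $Z=0$ there. Through any other facet the flux of $Z$ is at most $C$, because both maps are $Ct_a/h_\tau$-Lipschitz and differ by at most $Ct_a$. Hence
\begin{equation}\label{cut1}
\Big|d(A)-\int_A[f_1]dx\Big|\leq C\,\#\partial A.
\end{equation}

We next compare $f_1$ with $f$. By \eqref{osc} and the definition of $O_a$, the functions $[f]$ and $[f_1]$ and the new field $Z$ vanish except on simplices $\tau$ with $\tau^+\subset O_a$. On such a simplex, \eqref{scales} gives
$$
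\int_\tau|[f_1]|dx\leq C\qquad\hbox{and}\qquad\int_\tau|Z|dx\leq Ch_\tau.
$$
Let $\chi$ be the function, affine on each simplex of $\cK$, which equals $1$ at the vertices of $A$ and $0$ at the others. If $\chi\neq1_A$ on such a $\tau$, then $\tau\notin A$ and $\tau$ shares a vertex with a member of $A$. One of the facets containing this vertex is then an edge leaving $A$. So there are at most $C\,\#\partial A$ such simplices. Testing \eqref{homotopy} with $\chi$, we get
\begin{equation}\label{cut2}
\Big|\int_A[f_1]dx-\int\chi[f]dx\Big|\leq C\,\#\partial A.
\end{equation}
Finally $|J|\leq J+2g$, so $\int|[f]|dx\leq Ct_a^{-N}(|B_a|+2\mu(B_a))\leq C$. For $A=\cG_a$ we have $\int\chi[f]dx=1$. Together with \eqref{cut1} and \eqref{cut2}, this proves \eqref{cut}.

Set one positive site aside. The signed count $d'$ of the others has total zero. Since $\cG_a$ is connected, \eqref{cut} gives $|d'(A)|\leq C\,\#\partial A$ for every $A$. By the max-flow min-cut theorem with integer capacities \cite{ff}, $d'$ is the divergence of an integer flow bounded by $C$. Decomposing this flow into paths, we pair the remaining positive sites with the negative ones, along walks in $\cG_a$ which together visit each node at most $C$ times.

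\subsubsection*{Step 4} {\em Joining two sites.}
Let $S^-$ and $S^+$ be two sites of the same type $\rho$, with opposite signs if $\dim\rho=N$. Put $a:=\min\rho$, and suppose given a walk in $\cG_a$ from one site to the other.

There is a colour preserving simplicial isomorphism $\iota:S^-\to S^+$ which reverses the orientation of $\RR^N$. This is automatic if $\dim\rho=N$; otherwise we can exchange two vertices of colour $a$. Choose a facet of $\cK_3$ in $\partial S^-$ which contains a vertex of $\cK_2$ of colour $a$. Subdivide its interior so that it contains a small $(N-1)$-simplex $P$, and make the corresponding subdivision in $\partial S^+$.

By Step 2, the walk gives a gallery $\beta_1,\dots,\beta_l$ of colour $a$, with $l\geq2$, $P\subset\partial\beta_1$ and $\iota(P)\subset\partial\beta_l$. Choose a small $(N-1)$-simplex inside each facet crossed. By (P1), and since $\iota$ reverses orientation, these simplices are the successive cross-sections of a PL tube
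$$
T:P\times[0,l]\to V,\qquad T(z,0)=z,\quad T(z,l)=\iota(z),\quad T(P\times[j-1,j])\subset\beta_j,
$$
which is affine on each $P\times\{j\}$.

The dumbbell formed by $S^-$, the tube and $S^+$ is a PL ball. Let $P'$ be the coloured $(N-1)$-ball $\overline{\partial S^-\setminus P}$, so that $\partial P'=\partial P$. The maps $\iota$ and $T$ identify the boundary of the dumbbell with that of $P'\times[0,l]$.

Extend this identification to a PL homeomorphism. On the inner segments of the tube, use a fixed PL homeomorphism $P'\to P$ equal to the identity on $\partial P$. On each of the two end balls, made of a site and the adjacent segment, use coning. Triangulate the prisms $P'\times[j-1,j]$ without new vertices, and redefine $w$ on the dumbbell by
\begin{equation}\label{move}
w(z,r):=w(z)\ \hbox{ for }(z,r)\in P'\times[0,l].
\end{equation}
This does not change $w$ on the boundary of the dumbbell. By (P2), triangulate the rest of each $\beta_j$, giving all new vertices the colour $a$.

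This operation has the following effects.
\begin{itemize}
\item[$\diamond$] The dumbbell now contains no simplex with $N+1$ colours.
\item[$\diamond$] The fibre over $\hat\rho'$ is unchanged unless $\rho'\subset\rho$.
\item[$\diamond$] If $\rho'\subset\rho$ and $\dim\rho'\geq1$, the part of this fibre inside the two sites is replaced by the cylinder $(\partial S^-\cap w^{-1}(\hat\rho'))\times[0,l]$.
\end{itemize}
In $\cK_2$, the set $\partial S^-\cap w^{-1}(\hat\rho')$ is convex and not empty if $\rho'\neq\rho$. If $\rho'=\rho$, it is a sphere of dimension $N-1-\dim\rho$. By (P3), it has the same number of components in $\cK_3$.

\subsubsection*{Step 5} {\em Choice of the sites to be joined.}
First join all the pairs found in Step 3. This gives (ii). Then treat the simplices $\rho$ of dimension $N-1,\dots,1$, in this order.

Consider the fibre over $\hat\rho$ when the turn of $\rho$ comes. In $\cK_3$, its intersection with each $N$-simplex $\delta$ of $\cK_1$ was connected or empty, by (P3). The earlier operations which affect it have deleted its parts inside some sites, whose boundaries it meets in connected sets, and have attached cylinders to these sets. Therefore each of its components passes through both sites of type $\rho$ of some $\delta$.

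Choose one such $\delta$ for each component. Put $a:=\min\rho$, and take a walk which runs twice along every edge of a spanning tree of $\cG_a$. Number the components in the order in which this walk first reaches their chosen simplices. Following the walk, join the second site of each component to the first site of the next.

If $\dim\rho\leq N-2$, the spheres of Step 4 are connected, so the fibre becomes connected. If $\dim\rho=N-1$, the fibre is a compact one-dimensional manifold which ends only at simplices with $N+1$ colours. By (ii), it consists of one arc and some circles. Each operation cuts two different components, at least one of which is a circle, and connects their ends in pairs. This merges the two components, and again the fibre becomes connected. Later operations do not change it, which gives (iii).

A colour $b$ now present in $\tau$ is equal or adjacent to some $a\in\col(\tau)$. So $f(\tau)\subset\St(a)\subset B_b$, which is (i).

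\subsubsection*{Step 6} {\em The refinement is bounded.}
For each $\rho$, the walks used visit a given $\tau$ at most $C$ times. They visit it only if $\min\rho\in\col(\tau)$, which holds for at most $C$ simplices $\rho$. So every simplex of $\cK_3$ is crossed by at most $C$ segments of tubes.

The effects listed in Step 4 do not depend on the position of the tubes, so we can install them all at once. In each facet choose disjoint cross-sections, one for each crossing. In each $N$-simplex, (P1) provides disjoint segments with the prescribed ends, because $N\geq3$. All the data involved in one $\tau$ range in a finite set, and so the refinement is bounded.\hfill$\square$

\section{Inflation of simplicial maps}

This section proves Proposition \ref{inflation}. Most simplices are flattened by $w$. We give them volume by working on the cells dual to $\cL$, in order of increasing dimension.

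\subsection{Preliminaries}

Distances in a simplex $\delta$ of the refinement are now measured in its barycentric coordinates, and likewise in $\cL$. We write $J_d$ for the $d$-dimensional Jacobian, with $J_0:=1$. For $\rho\in\cL$ of dimension $N-d$, put
$$
\rho^*:=\big\{y\in U:\lambda_a(y)=\max_b\lambda_b(y)\hbox{ for all }a\in\rho\big\},\qquad X_\rho:=w^{-1}(\rho^*).
$$
The set $X_\rho$ is the union of the $d$-dimensional convex polytopes $\delta_\rho:=\delta\cap X_\rho$, where $w(\delta)\supset\rho$. By (i) there are finitely many of them. Let $\partial\rho^*$ and $\partial X_\rho$ be the unions of the sets $(\rho')^*$ and $X_{\rho'}$, respectively, over $\rho'\supsetneq\rho$. Let $X^d$ be the union of all $X_\rho$ with $\dim\rho=N-d$, so that $X^N=V$.

The dual cell $\rho^*$ is the cone over $\partial\rho^*$ with apex $\hat\rho$. This structure lifts to $X_\rho$. For $x\in X_\rho$, let $o(x)\in w^{-1}(\hat\rho)$ be obtained by cancelling the barycentric coordinates whose colours are not in $\rho$, and normalizing the others. Then
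\begin{equation}\label{collar}
(\xi,r)\mapsto x=(1-r)o(\xi)+r\xi
\end{equation}
is a homeomorphism from $\partial X_\rho\times]0,1]$ onto $X_\rho\setminus w^{-1}(\hat\rho)$. It preserves simplices and is $C$-Lipschitz in each of them. Its inverse is given by
$$
w(x)=(1-r)\hat\rho+rw(\xi),\qquad r\xi=x-(1-r)o(x).
$$
Hence $|\nabla r|\leq C$ and $|\nabla\xi|\leq C/r$.

We call a function $\pi$ on a polytope {\em admissible} if it is positive and continuous on an open subset of full measure, and $\pi^{-s}$ is integrable. Returning to Euclidean units, we see that Proposition \ref{inflation} is the case $d=N$ of the following lemma.

\begin{lemma}\label{induction}
Let $0\leq d\leq N$. For $\dim\rho=N-d$ and $w(\delta)\supset\rho$, let $m(\delta,\rho)>0$ satisfy $\sum_\delta m(\delta,\rho)\leq1$. Then there is a continuous map $v:X^d\to U$ such that:
\begin{itemize}
\item[$\diamond$] $v(X_\rho)\subset\rho^*$ whenever $\dim\rho\geq N-d$;
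\item[$\diamond$] $v$ is injective outside an $\mathcal H^d$-null set;
\item[$\diamond$] on each $d$-dimensional cell $\delta_\rho$, $v$ is $C$-Lipschitz and $J_dv\geq m(\delta,\rho)\pi$ a.e., where $\pi$ belongs to a finite list of admissible functions depending only on $N$.
\end{itemize}
\end{lemma}

\subsection{Proof of Lemma \ref{induction}}

For $d=0$, each $X_\rho$ is a single point by (ii), and we take $v=w$. Let $d\geq1$ and assume the lemma for $d-1$. Below, $\dim\rho=N-d$.

\subsubsection*{Step 1} {\em Chambers and doors.}
Call two $N$-simplices $\rho$-adjacent if they share a facet whose colours include $\rho$. A {\em chamber} is a class, for the equivalence relation generated by $\rho$-adjacency, among the simplices $\delta$ with $w(\delta)=\rho$. For these simplices $w$ is constant on $\delta_\rho$.

Every chamber $\cC$ is $\rho$-adjacent to a simplex $\delta$ with $w(\delta)\supsetneq\rho$. If $\rho$ is a vertex, this holds because $\cC$ is finite. Otherwise, note that the simplices around a face in a manifold are joined by galleries through facets containing that face. By (iii), all simplices with $w(\delta)\supset\rho$ are therefore connected by $\rho$-adjacency, and by (ii) one of them has $N+1$ colours.

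Choose one such $\delta$ for each chamber and call it the {\em door} of the chamber. It has exactly one vertex whose colour is not in $\rho$. So, for a given $\rho$, it is the door of only one chamber. Put $m(\cC):=\sum_{\delta'\in\cC}m(\delta',\rho)$. For $w(\delta)\supsetneq\rho$, let
$$
\tilde m(\delta,\rho):=
\begin{cases}
m(\delta,\rho)+m(\cC)&\hbox{if }\delta\hbox{ is the door of }\cC,\\
m(\delta,\rho)&\hbox{if }\delta\hbox{ is not a door.}
\end{cases}
$$
Then $\sum_\delta\tilde m(\delta,\rho)\leq1$. We define $v$ on $X^{d-1}$ by the induction hypothesis, with the weights
$$
m'(\delta,\rho'):=\frac1{N+1}\sum_{\rho\text{ facet of }\rho'}\tilde m(\delta,\rho).
$$
We denote the resulting admissible functions by $\pi'$.

\subsubsection*{Step 2} {\em Coning.}
In the coordinates \eqref{collar}, put
$$
v_0(\xi,r):=(1-r)\hat\rho+r\,v(\xi),
$$
and put $v_0:=\hat\rho$ on $w^{-1}(\hat\rho)$. By the bounds on $\nabla r$ and $\nabla\xi$, this defines a continuous map $X_\rho\to\rho^*$, which is $C$-Lipschitz on each cell and extends $v$. It is injective outside $w^{-1}(\hat\rho)$ and a null set. If $w(\delta)\supsetneq\rho$, then
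\begin{equation}\label{conejac}
J_dv_0\geq c\,\tilde m(\delta,\rho)\,r^{d-1}\pi'(\xi)\ \hbox{ on }\delta_\rho.
\end{equation}
The function $r^{d-1}\pi'(\xi)$ is admissible, because \eqref{collar} is Lipschitz and $(d-1)s<1$. It remains to modify $v_0$ on the chambers, where it is constant.

Fix a chamber $\cC$ with door $\delta$, and put $\rho':=w(\delta)$. On $\delta_{\rho'}\times[0,1]$, the map \eqref{collar} is a bi-Lipschitz parametrization of $\delta_\rho$. Its face $r=0$ is a facet of a cell of the chamber.

Choose a $(d-1)$-simplex $P$ in the relative interior of $\delta_{\rho'}$ on which $\pi'\geq c$. It can be taken from a finite list. By \eqref{conejac},
\begin{equation}\label{doorjac}
J_dv_0\geq c\,m(\cC)\,r^{d-1}\ \hbox{ on the prism }P\times[0,1].
\end{equation}
The image of this prism will be shared between the prism and the whole chamber.

\subsubsection*{Step 3} {\em Cutting a chamber into one tube.}
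We construct a map $\Sigma$ from $P\times[0,l]$ onto $\bigcup_{\delta'\in\cC}\delta'_\rho$, for some integer $l$, such that:
\begin{itemize}
\item[$\diamond$] $\Sigma(\xi,0)=o(\xi)$;
\item[$\diamond$] $\Sigma$ embeds each $P\times[j-1,j]$ in the cell of one simplex $\delta_j\in\cC$, by a PL map from a finite list, and no simplex is used more than $N+1$ times;
\item[$\diamond$] $\Sigma$ is injective except for identifications within $\Lambda:=(\partial P\times[0,l])\cup(P\times\{l\})$;
\item[$\diamond$] the image of $\Sigma$ meets the other cells only in $\Sigma(\Lambda)\cup\Sigma(P\times\{0\})$.
\end{itemize}
If $d=1$, the cells of $\cC$ form an arc starting at the door, and we parametrize this arc.

Let $d\geq2$. Take a spanning tree of $\cC$ for $\rho$-adjacency. Mark the facets of cells which correspond to its edges, and also the facet shared with the door. Inside each marked facet choose two disjoint $(d-1)$-simplices, called {\em ports}. One of the ports at the door is $o(P)$.

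In each cell, arrange the marked facets in a cycle, and pair the second port of each with the first port of the next. If $d=2$, use the cyclic order along the boundary of the cell. By (P1), the cell can be cut into PL balls, one for each pair. Each ball is a copy of $P\times[0,1]$ whose ends are mapped affinely onto the two ports.

By induction from the leaves, the balls of a subtree form a single tube joining the two ports of its root facet. So all the balls form a single tube which starts at $o(P)$. This is $\Sigma$.

\subsubsection*{Step 4} {\em Folding the tube into the prism.}
Identify $P$ with a regular simplex of $\RR^{d-1}$ centred at the origin, and let $\|\cdot\|$ be its gauge. Consider the tent and its roof,
$$
\Delta:=\{(\xi,r):r\geq0,\ \|\xi\|+2r\leq1\}\subset P\times[0,1],\qquad\zeta(\xi):=\big(\xi,\tfrac12(1-\|\xi\|)\big).
$$
On the prism, redefine
$$
v(\xi,r):=v_0\big(\xi,\ r+\tfrac12(1-r)(1-\|\xi\|)\big).
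$$
This does not change the map for $r=1$ or $\xi\in\partial P$. It preserves \eqref{conejac} up to a constant, and it leaves $v_0(\Delta)$ unused up to a null set.

Let $R:[0,l-1]\to[\frac12,1]$ be the continuous function with $R(0)=1$ and
$$
R'=-\frac{m(\delta_j,\rho)}{2(N+1)m(\cC)}\ \hbox{ on }]j-1,j[.
$$
Fix a PL homeomorphism $\Psi:P\times[0,1]\to\Delta$ with $\Psi(\xi,0)=\zeta(\xi)$. Define $\Phi:P\times[0,l]\to\Delta$ by
$$
\Phi(\xi,z):=
\begin{cases}
R(z)\zeta(\xi)&\hbox{if }z\leq l-1,\\
R(l-1)\Psi(\xi,z-l+1)&\hbox{if }z\geq l-1.
\end{cases}
$$
This is a $C$-Lipschitz homeomorphism, which sends the successive segments of the tube to nested shells of the tent. It maps $\Lambda$ to the base $r=0$, where $v_0=\hat\rho$. So the formula
$$
v\circ\Sigma:=v_0\circ\Phi
$$
defines $v$ on the chamber, and it matches the new definition on the prism.

Do this for all chambers, and put $v:=v_0$ elsewhere. The map $v$ is continuous and $C$-Lipschitz on each cell. It maps $X_\rho$ into $\rho^*$, and it is injective outside a null set.

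Finally, we estimate the Jacobian on a chamber. On $P\times[j-1,j]$ with $j<l$, we have
$$
J_d\Phi=\tfrac12R^{d-1}|R'|\geq c\,\frac{m(\delta_j,\rho)}{m(\cC)},
$$
and the coordinate $r$ of $\Phi$ is at least $\frac14(1-\|\xi\|)$. By \eqref{doorjac},
$$
J_d(v_0\circ\Phi)\geq c\,m(\delta_j,\rho)(1-\|\xi\|)^{d-1}.
$$
On the last segment $\Phi$ is $C$-bi-Lipschitz, so
$$
J_d(v_0\circ\Phi)\geq c\,m(\delta_l,\rho)\dist(\cdot,\Lambda)^{d-1}.
$$
Since $(d-1)s<1$, these bounds define admissible functions on the cells, and by Step 3 they belong to a finite list.\hfill$\square$

\end{document}
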